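# Pure Point Floquet Spectrum on Arbitrary Surfaces and Reducibility of Two-Frequency Systems of Any Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schrödinger equation on any closed surface, or any planar domain of finite area, is stable for almost every frequency under a bounded time periodic potential, analytic in time and of arbitrary size. The only property of the Laplacian that we use is that its eigenvalue counting function grows at most linearly. The same theorem shows that every finite level quantum system with analytic two-frequency forcing is reducible for almost every frequency, however far it is from constant.

**Contents**

1. Introduction and statement of the theorem
2. The Floquet Hamiltonian in the Fourier basis: slow absorption of energy
3. Decay of Green's functions at fixed $\omega$: estimates in $x$
4. Estimates in $\omega$ and the elimination of the quasi-energy
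5. Proofs of the Theorem and the Corollaries

## 1. Introduction and statement of the theorem

Does a confined quantum particle remain bound when it is forced periodically? On a surface $M$ the equation is
$$i\partial_tu=-\Delta u+V(\cdot,\omega t)u. \tag{1.1}$$
Existing stability proofs use gaps in the unperturbed spectrum or explicit eigenfunctions. A general surface offers neither. Its eigenvalues have constant mean spacing, and the individual spacings may be arbitrarily small. To our knowledge, the question has been open there even for small $V$.

We answer it for almost every $\omega$, and for $V$ of any size. More generally, we study
$$i\partial_tu=(H_0+V(\omega t))u \tag{1.2}$$
on a separable Hilbert space $\mathcal H$. Here $H_0$ is self-adjoint with compact resolvent, and need not be semibounded. Let $\mathcal N(\lambda)$ count its eigenvalues in $[-\lambda,\lambda]$, with multiplicity. We assume that, for some $\rho,C,\sigma>0$,
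$$\mathcal N(\lambda)\le\rho\lambda\quad\text{for all large }\lambda, \tag{1.3}$$
$$V(\theta)=\sum_{k\in\mathbb Z}V_ke^{-ik\theta},\qquad V_{-k}=V_k^*,\qquad \|V_k\|\le Ce^{-\sigma|k|}. \tag{1.4}$$

*The Floquet Hamiltonian and the meaning of stability.*

Let $U(t,s)$ be the propagator of (1.2), and let $\mathbb T=\mathbb R/2\pi\mathbb Z$ carry normalized measure. The Floquet Hamiltonian is
$$K=-i\omega\partial_\theta+H_0+V(\theta)\quad\text{on }L^2(\mathbb T;\mathcal H).$$
It satisfies
$$(e^{-itK}\psi)(\theta)=U(\theta/\omega,\theta/\omega-t)\,\psi(\theta-\omega t). \tag{1.5}$$
If $K$ has pure point spectrum, then so does $U(2\pi/\omega,0)$. Every solution of (1.2) is then almost periodic, with precompact orbit. This is stability in the sense of Enss and Veselić [EV].

A stronger property, with $\mathcal H^r=D(|H_0|^r)$, is
$$\sup_{t\in\mathbb R}\|U(t,0)\|_{\mathcal H^r\to\mathcal H^r}<\infty. \tag{1.6}$$
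Call an integer $r\ge1$ *admissible* if $V$ is a smooth function of $\theta$ with values in the bounded operators on $\mathcal H^{r-1}$. The value $r=1$ is always admissible.

**Theorem.** *Assume (1.3) and (1.4).*

*(i) For almost every $\omega>0$, $K$ has pure point spectrum. It has an orthonormal basis of eigenfunctions in $C^\infty(\mathbb T;D(H_0))$.*

*(ii) There is an absolute constant $c_0>0$ such that, if $\rho\sup_\theta\|V'(\theta)\|\le c_0$, then (1.6) holds for almost every $\omega>0$ and every admissible $r$.*

**Corollary 1.** *Let $M$ be a closed Riemannian surface, or an open subset of $\mathbb R^2$ of finite area with Dirichlet conditions. Let $V:\mathbb T\to L^\infty(M;\mathbb R)$ be real analytic. For almost every $\omega>0$ the following hold.*

*(a) The Floquet Hamiltonian of (1.1) has pure point spectrum, and all $L^2$ solutions are almost periodic.*

*(b) If $\operatorname{Area}(M)\sup|\partial_\theta V|\le2\pi c_0$, then (1.6) holds for $r=1$. If in addition $M$ is closed and $V$ is smooth, then*
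$$\sup_t\|u(t)\|_{H^s}\le C_s\|u(0)\|_{H^s}\quad\text{for all }s\ge0. \tag{1.7}$$

*(c) If $M$ is closed with ergodic geodesic flow and $V$ is smooth, then (1.7) holds without a smallness condition.*

Since $H_0$ need not be semibounded, it can represent a second forcing frequency. This gives a global reducibility theorem.

**Corollary 2.** *Let $H$ be a real analytic map from $\mathbb T^2$ to the Hermitian $p\times p$ matrices. For every $\omega_1\ne0$ and almost every $\omega_2$, the system*
$$i\dot u=H(\omega_1t,\omega_2t)u \tag{1.8}$$
*is reducible. That is, there are $P\in C^\infty(\mathbb T^2;U(p))$ and a real diagonal matrix $H_\infty$ such that $P(\omega_1t,\omega_2t)e^{-itH_\infty}$ is a fundamental matrix.*

*A sketch of the proof.*

The plan comes from Wang's work on the harmonic oscillator [W], another problem with linearly growing eigenvalues. One views $K$ as a lattice operator and estimates its Green's functions in an auxiliary energy $x$. The combination $x=E+n\omega$ converts these into estimates in $\omega$. Finally, the eigenvalues of distinct boxes move at different speeds as $\omega$ varies, and this eliminates the quasi-energy $E$ [W, Lemma 4.3]. Elimination by varying the frequency goes back to [BoG].

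In [W] the Green's function estimates rest on small coupling and on the Hermite functions. We replace these by two arguments.

First, for most $\omega$, states cannot absorb energy at a steady rate (section 2). At a complex frequency, steadily moving wave packets become approximate null vectors of the Floquet operator. Jensen's inequality in $\omega$ limits the number of such vectors. This step is inspired by Herman's subharmonicity method [He] and by Kotani theory [Ko].

Second, slow transport makes the Green's function at distance $\eta$ from the real axis decay at a rate much larger than $\rho\eta$. This use of transport follows Germinet and Klein [GK]. Returning to the real axis costs only $O(\rho\eta)$ on average, as in the Thouless formula, so some decay survives (section 3). The comparison resembles the localization heuristic of [CIS].

*Some perspectives.*

A null set of frequencies must be excluded. Let $H_0=\operatorname{diag}(j)$ on $\ell^2(\mathbb N)$, let $a$ be the right shift, and let $V=\epsilon(e^{-i\theta}a+e^{i\theta}a^*)$. At $\omega=1$, a rotating frame turns the Hamiltonian into $\epsilon(a+a^*)$, which has continuous spectrum.

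We do not prove (1.7) for large $V$ on non-ergodic surfaces. Condition (1.3) excludes Laplacians in dimension three, and systems (1.8) with three frequencies.

*Related results.*

For growing gaps, Howland [Ho] excluded absolutely continuous spectrum. Pure point spectrum for small perturbations is known in one dimension [DS, BG, W, GT, HW]. In higher dimension it is known for small perturbations on tori [EK], of the isotropic oscillator [GP], and on Zoll manifolds [FGN]. The bounds $t^\epsilon$ on Sobolev norms in [MR, BGMR] also require special spectra. For the kicked rotor, Bourgain [B] treated small kicks. Shi and Wen [SW] recently obtained localization at all couplings, using Weyl sums.

The spectral problem for (1.8) was studied in [BJL]. Near constants, Krikorian proved reducibility for almost every parameter in suitable families [Kr1], while Eliasson constructed non-reducible systems [E]. Far from constants, reducible cocycles are known to be dense under an arithmetic condition [Kr2, Kar]. Density does not decide the behaviour of a given $H$; Corollary 2 does, for almost every frequency. See [CMC, YB] for the physical problem.

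## 2. The Floquet Hamiltonian in the Fourier basis: slow absorption of energy

Rescaling time preserves $\rho\sup\|V'\|$. It therefore suffices to treat $\omega\in\Omega=[1,2]$. Fix $v_0>0$ with $v_0\ge\sup\|V'\|$.

Let $N=i\partial_\theta$. Write $P_n$ for the projection onto $e^{-in\theta}\mathcal H$, and $P_\Lambda=\sum_{n\in\Lambda}P_n$. Let $S$ be multiplication by $e^{-i\theta}$. Then
$$K=H_0-\omega N+V,\qquad S^{-1}KS=K-\omega. \tag{2.1}$$
Since $i[K,N]=V'$,
$$e^{itK}Ne^{-itK}=N+tQ_t,\qquad Q_t=\frac1t\int_0^te^{isK}V'e^{-isK}\,ds,\qquad \|Q_t\|\le v_0. \tag{2.2}$$

**In the rest of this section, $d=\dim\mathcal H$ is finite.** Constants do not depend on $d$, $H_0$ or $\omega$. They depend on $V$ only through $v_0$ and the constants in (1.4).

Let $\|\cdot\|_2$ be the Hilbert–Schmidt norm. For multiplication by a matrix function $A(\theta)$, put
$$\|A\|_{\rm av}^2=\frac1d\int_{\mathbb T}\operatorname{tr}A^*A=\frac1d\|AP_n\|_2^2\qquad(n\text{ arbitrary}).$$
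On such functions, $e^{itK}Ae^{-itK}=e^{it\mathcal L}A$, where
$$\mathcal LA=-i\omega A'+[H_0+V,A]$$
is self-adjoint for this norm. Thus
$$Q_t=\varphi(t\mathcal L)V',\qquad \varphi(y)=\frac{e^{iy}-1}{iy}. \tag{2.3}$$
In particular $\int\operatorname{tr}Q_t=0$ and $\|Q_{-t}\|_{\rm av}=\|Q_t\|_{\rm av}$. Also, $t\|Q_t\|_{\rm av}$ is subadditive for $t>0$.

**Proposition 2.1.** *For every $v>0$ there is $C_v$ such that, for all $T_*\ge C_v$,*
$$\operatorname{mes}\{\omega\in\Omega:\ \|Q_t\|_{\rm av}>v\text{ for some }|t|\ge T_*\}\le\frac{C_v}{\log\log T_*}.$$

### 2.1 Complex frequencies

Put $Y=N-\frac12$ and $\Sigma=\operatorname{sgn}Y$. For this section we add $\omega/2$ to $K$, so that $K=H_0-\omega Y+V$. This does not change $Q_t$.

Write $V=V_{\rm d}+V_{\rm o}$, where $V_{\rm d}$ commutes with $\Sigma$ and $V_{\rm o}$ anticommutes with it. Then $\Sigma V_{\rm o}=iF$, with $F$ self-adjoint. The operator $|F|$ commutes with $\Sigma$, and
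$$\operatorname{tr}|F|\le d\sum_k|k|\|V_k\|\le Cd.$$
Let $B=F_+^{1/2}$, where $F_+$ is the positive part of $F$. For $x\in\mathbb R$ and $\zeta=\omega+i\beta$ with $\beta>0$, define
$$A_0=\zeta|Y|+\Sigma(x-H_0-V_{\rm d})+i|F|,\qquad \Theta=\operatorname{Im}A_0=\beta|Y|+|F|\ge\beta/2.$$
The operator $A_0$, with domain $D(N)$, is invertible, and
$$-\Sigma(K-i\beta Y-x)=A_0-2iB^2. \tag{2.4}$$

We use Kato's smoothing identity [Ka2]:
$$\int_{\mathbb R}\|\Theta^{1/2}A_0^{-1}f\|^2dx=\pi\|f\|^2. \tag{2.5}$$
To check it, restrict to an eigenspace of $\Sigma$. There $A_0=Z\pm x$, so $A_0^{-1}=-i\int_0^\infty e^{it(Z\pm x)}dt$. Now combine Plancherel's theorem with $\frac{d}{dt}\|e^{itZ}f\|^2=-2\|\Theta^{1/2}e^{itZ}f\|^2$.

Define
$$\mathcal S(x,\zeta)=1-2iBA_0^{-1}B.$$
It is holomorphic for $\operatorname{Im}\zeta>0$, and $\mathcal S-1$ is trace class. Expanding the square, with $u=A_0^{-1}Bf$, gives
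$$\|\mathcal Sf\|^2=\|f\|^2-4\langle u,(\Theta-B^2)u\rangle,\qquad \Theta-B^2\ge\beta|Y|. \tag{2.6}$$
So $\mathcal S$ is a contraction. For $0<\delta<1$, let $r_\delta(x,\zeta)$ be the number of its singular values below $\delta$.

**Lemma 2.2.** *For $0<\beta\le1$,*
$$\int_\Omega\int_{\mathbb R}r_\delta(x,\omega+i\beta)\,dx\,d\omega\le\frac{Cd}{\log(1/\delta)}.$$

*Proof.* The function $q=-\log|\det\mathcal S|$ is nonnegative and superharmonic in $\zeta$, and $q\ge r_\delta\log(1/\delta)$.

At $\zeta_0=i(2+8\|F\|)$ we have $\|\mathcal S-1\|\le\frac12$. Since $-\log s\le1-s^2$ on $[\frac12,1]$, (2.6) gives
$$q(x,\zeta_0)\le\operatorname{tr}(1-\mathcal S^*\mathcal S)\le4\|\Theta^{1/2}A_0^{-1}B\|_2^2.$$
By (2.5), $\int q(x,\zeta_0)\,dx\le4\pi\operatorname{tr}F_+\le Cd$.

For each $x$, the value $q(x,\zeta_0)$ dominates the Poisson integral of $q(x,\cdot)$ over the line $\operatorname{Im}\zeta=\beta$. The Poisson kernel is bounded below on $\Omega$, uniformly in $\beta$. Integrating in $x$ proves the lemma. $\square$

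**Lemma 2.3.** *Let $0<\beta\le1$, and let $D$ be bounded with $D^*D\le\beta|Y|$. Let $\psi(t)$ be Hilbert–Schmidt operators, measurable in $\omega$, such that $\psi$, $\partial_t\psi$ and $Y\psi$ are continuous and rapidly decreasing in $t$. Put $f=(K-i\beta Y-i\partial_t)\psi$. Then*
$$\int_\Omega\!\int\|D\psi\|_2^2\,dt\,d\omega\le\frac{Cd}{\log(1/\delta)}\sup_\omega\Big(\int\|D\psi\|\,dt\Big)^2+\frac C{\delta^2}\int_\Omega\Big(\int\|f\|_2\,dt\Big)^2d\omega.$$

*Proof.* Let $\hat\psi(x)=\int e^{ixt}\psi(t)dt$. Then $(K-i\beta Y-x)\hat\psi=\hat f$. Put $\phi=B\hat\psi$ and $\xi=-A_0^{-1}\Sigma\hat f$. By (2.4),
$$\hat\psi=2iA_0^{-1}B\phi+\xi,\qquad \mathcal S\phi=B\xi.$$

Split $\phi=\phi_1+\phi_2$, with $\phi_1=1_{[0,\delta)}(|\mathcal S|)\phi$. Then $\phi_1$ has rank at most $r_\delta$, and $\|\phi_2\|_2\le\delta^{-1}\|B\xi\|_2$. By (2.6), $\|2DA_0^{-1}B\|\le1$.

Hence $D\hat\psi$ is the sum of an operator of rank at most $r_\delta$ and an operator of Hilbert–Schmidt norm at most $2\delta^{-1}\|\Theta^{1/2}\xi\|_2$. Project onto the range of the first operator and onto its complement. This gives
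$$\|D\hat\psi\|_2^2\le r_\delta\|D\hat\psi\|^2+4\delta^{-2}\|\Theta^{1/2}\xi\|_2^2.$$

We have $\|D\hat\psi\|\le\int\|D\psi\|dt$. By (2.5) and Minkowski's inequality,
$$\int\|\Theta^{1/2}\xi\|_2^2\,dx\le\pi\Big(\int\|f\|_2\,dt\Big)^2.$$
Integrate in $x$ and $\omega$, and apply Plancherel's theorem and Lemma 2.2. $\square$

### 2.2 Proof of Proposition 2.1

We may assume $v<v_0$. Constants may now depend on $v$.

*Choice of a time scale.* We use the pigeonhole form of the mean ergodic theorem, cf. [AGT]. Let $\epsilon=(\log T_*)^{-1/3}$, and let $\nu_\omega$ be the spectral measure of $V'$ for $\mathcal L$. Its mass is at most $v_0^2$. The sets
$$\mathcal Z_T=\{y:\epsilon^2\le T|y|\le\epsilon^{-2}\},\qquad T=\epsilon^{-5k},\quad k=1,\dots,\lfloor\epsilon^{-2}\rfloor,$$
are disjoint. Fix one such $T$ with $\int_\Omega\nu_\omega(\mathcal Z_T)d\omega\le C\epsilon^2$. For large $T_*$ we have $T\le T_*$. Put
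$$s=\epsilon T,\qquad R=Q_s,\qquad \epsilon_\omega=\epsilon+\nu_\omega(\mathcal Z_T)^{1/2}.$$

In (2.3), use $|\varphi'|\le1$ for $T|y|<\epsilon^2$, $|\varphi|\le1$ on $\mathcal Z_T$, and $|\varphi(y)|\le2/|y|$ on the rest. This gives
$$|t|\,\|Q_t-R\|_{\rm av}\le C\epsilon_\omega T(1+|t|/T)^2,\qquad\int_\Omega\epsilon_\omega^2\,d\omega\le C\epsilon^2. \tag{2.7}$$
By (2.2), $\|[N,e^{itK}V'e^{-itK}]\|\le\|V''\|+2|t|v_0^2$. Hence $\|[N,R]\|\le C\epsilon T$.

*Wave packets.* Let $v_1=v^2/(16v_0)$. Fix $h\in C_c^\infty(0,\infty)$ with $0\le h\le1$ and $h=1$ on $[v_1,v_0]$. Put $\beta=T^{-2}$ and
$$g_t(y)=h(y)e^{-\beta yt^2/2},\qquad X_t=e^{-\beta tY}1_{[T,2T]}(Y),\qquad \psi(t)=e^{-itK}g_t(R)X_t.$$
We have $\|g_t\|_{C^2}\le Ce^{-ct^2/T^2}$. Fourier inversion and the bound $\|[N,e^{iyR}]\|\le|y|\|[N,R]\|$ give
$$\|[N,g_t(R)]\|\le C\epsilon Te^{-ct^2/T^2}. \tag{2.8}$$

By (2.2), the error term in Lemma 2.3 is exactly
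$$f(t)=-i\beta e^{-itK}\big\{t(Q_t-R)g_t(R)+[N,g_t(R)]\big\}X_t.$$
Every matrix function $A$ satisfies $\|AX_t\|_2\le C\sqrt{dT}\,e^{2|t|/T}\|A\|_{\rm av}$. Take $D=(2T)^{-1/2}1_{[T/2,\infty)}(Y)$, so that $D^2\le\beta|Y|$. Then (2.7) and (2.8) yield
$$\int\|f\|_2\,dt\le C\sqrt{dT}\,\epsilon_\omega,\qquad\int\|D\psi\|\,dt\le C\sqrt T. \tag{2.9}$$

For a lower bound, let $W=e^{-itK}g_t(R)$ with $|t|\le T/(4+4v_0)$, and let $n-\frac12\ge T$. Since
$$[N,W]=e^{-itK}\big(tQ_tg_t(R)+[N,g_t(R)]\big),$$
we have
$$\|1_{Y<T/2}WP_n\|_2\le\frac2T\|[N,W]P_n\|_2\le\sqrt d\,\Big(\frac12\|g_t(R)\|_{\rm av}+C\epsilon\Big).$$
On the other hand, $\|WP_n\|_2=\sqrt d\,\|g_t(R)\|_{\rm av}$, and $g_t\ge ch$ for these $t$. Summing over $n$ and integrating in $t$ gives
$$\int\|D\psi\|_2^2\,dt\ge dT\big(c\|h(R)\|_{\rm av}^2-C\epsilon^2\big). \tag{2.10}$$

*Conclusion.* Insert (2.9) and (2.10) into Lemma 2.3, with $\delta=\sqrt\epsilon$. We obtain
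$$\int_\Omega\|h(R)\|_{\rm av}^2\,d\omega\le\frac C{\log(1/\epsilon)}\le\frac C{\log\log T_*}.$$
The eigenvalue distribution of $R(\theta)$, averaged over $\theta$, has mean zero and is supported in $[-v_0,v_0]$. Its first absolute moment is thus twice the mean of its positive part. Therefore
$$\|R\|_{\rm av}^2\le2v_0\big(v_1+v_0\|h(R)\|_{\rm av}^2\big).$$
By Chebyshev's inequality, $\|R\|_{\rm av}\le v/2$ outside a set of measure $C/\log\log T_*$. For the remaining $\omega$ and all $|t|\ge T_*$, subadditivity gives
$$\|Q_t\|_{\rm av}\le\|R\|_{\rm av}+v_0s/|t|\le v/2+v_0\epsilon\le v.\qquad\square$$

## 3. Decay of Green's functions at fixed $\omega$: estimates in $x$

We return to general $\mathcal H$ and to $K$ as in (2.1). From now on, $C$ and $c$ may depend on $H_0$, $V$, $\rho$ and $v_0$. Numbered constants are absolute.

Let $G(z)=(K-z)^{-1}$. For an integer interval $\Lambda\subset[-R,R]$, let $K_\Lambda$ be the compression of $K$ to the range of $P_\Lambda$, and let $G_\Lambda$ be its resolvent. The operator $K_\Lambda$ is a bounded perturbation of $|\Lambda|$ copies of $H_0$. So it has at most
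$$|\Lambda|\,\mathcal N(a+2R+\|V\|) \tag{3.1}$$
eigenvalues in $[-a,a]$. By analytic perturbation theory [Ka1, Theorem VII.3.9], its eigenvalues $\mu$ and normalized eigenvectors $\phi$ can be chosen analytic in $\omega$. They satisfy
$$\mu'(\omega)=-\langle\phi,N\phi\rangle. \tag{3.2}$$

### 3.1 Barriers

For large $L$, set
$$m=\lfloor L^{1/100}\rfloor,\qquad w=m^2,\qquad\ell=2mw,\qquad\eta=\frac1{300\rho w},\qquad\tau=\ell^{-4}.$$
In this section, $\Lambda=[-\ell,\ell]$, $P_{\rm c}=P_{[-w,w]}$ and $\Gamma=P_{\Lambda^c}VP_\Lambda$.

We call $(x,\omega)$ a *barrier* if
$$\|G_\Lambda(x)\|\le\ell^2,\qquad\|\Gamma G_\Lambda(x)P_{\rm c}\|\le e^{-2m}.$$
For $\psi\in D(K)$ we have $P_\Lambda\psi=G_\Lambda(x)\big(P_\Lambda(K-x)\psi-\Gamma^*\psi\big)$. Together with (2.1), this shows that if $(E+n\omega,\omega)$ is a barrier, then
$$\|P_{[n-w,n+w]}\psi\|\le\ell^2\|(K-E)\psi\|+e^{-2m}\|\psi\|. \tag{3.3}$$

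Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Put $\chi_j=\chi(N/w-j+1)$. Since $\|[V,e^{iyN}]\|\le v_0|y|$, Fourier inversion of $\chi'$ gives
$$\|[V,\chi_j]\|\le C_1v_0/w.$$
Set $\epsilon_0=e^{-24}/(4C_1^2)$ and
$$b(z)=\|1_{|N|\ge w/4}\,G(z)P_0\|.$$
By (2.1), $\|1_{|N-n|\ge w/4}G(z)P_n\|=b(z+n\omega)$. Define $\mathcal A(x,\omega)$ as the average of
$$\sum_{|n|\le\ell}b(z+n\omega)^2$$
over the two arcs $\{|z-x|=\eta,\ |\operatorname{Im}z|\ge\eta/2\}$.

**Lemma 3.1.** *Let $L$ be large, and let $\mu$ run over the eigenvalues of $K_\Lambda$. Then $(x,\omega)$ is a barrier provided that*
$$\mathcal A(x,\omega)\le\frac{2\epsilon_0mw^2}{v_0^2},\qquad\sum_\mu\log^+\frac\eta{|x-\mu|}\le m,\qquad\min_\mu|x-\mu|\ge\ell^{-2}. \tag{3.4}$$

*Proof.* The two arcs make up two thirds of the circle. Hence, on at least one third of the circle,
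$$|\operatorname{Im}z|\ge\eta/2,\qquad\sum_{|n|\le\ell}b(z+n\omega)^2\le4\epsilon_0mw^2/v_0^2.$$
Fix such a $z$, and put $u_j=\|P_{[jw,\infty)}G(z)P_{\rm c}\|$. For $j\ge2$ we have $\chi_jP_{\rm c}=0$, so
$$P_{[jw,\infty)}GP_{\rm c}=P_{[jw,\infty)}G[V,\chi_j]GP_{\rm c}.$$

Let $I_j=[(j-1)w,(j-\frac14)w)$. A nonzero entry of $[V,\chi_j]$ outside $I_j\times I_j$ has indices at least $w/4$ apart. Thus, by (1.4),
$$u_j\le\gamma_ju_{j-1}+Ce^{-cw},\qquad\gamma_j=\frac{C_1v_0}w\|P_{[jw,\infty)}GP_{I_j}\|\le C.$$
Moreover,
$$\sum_{j=2}^{m+1}\gamma_j^2\le\frac{C_1^2v_0^2}{w^2}\sum_{|n|\le\ell}b(z+n\omega)^2\le e^{-24}m.$$
By the inequality of arithmetic and geometric means, $\prod_{j=2}^{m+1}\gamma_j\le e^{-12m}$. Since $u_1\le Cw$ and $w=m^2$, we get
$$u_{m+1}\le Cwe^{-12m}+mC^me^{-cw}\le e^{-11m}.$$

The same argument applies on the negative side. Consequently $\Gamma GP_{\rm c}$ and $\Gamma^*GP_{\rm c}$ have norm $O(e^{-11m})$. The resolvent identity
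$$\Phi(z):=\Gamma G_\Lambda(z)P_{\rm c}=\Gamma GP_{\rm c}+\Gamma G_\Lambda\Gamma^*GP_{\rm c}$$
then gives $\|\Phi(z)\|\le e^{-10m}$.

On the whole circle, $\|\Phi(z)\|\le C/|\operatorname{Im}z|$. The poles of $\Phi$ are simple and lie among the $\mu$. Jensen's formula, applied to the matrix elements of $\Phi$, yields
$$\log\|\Phi(x)\|\le-\frac{10}3m+C\log m+\sum_\mu\log^+\frac\eta{|x-\mu|}\le-2m.$$
The bound on $G_\Lambda(x)$ is the last condition in (3.4). $\square$

### 3.2 Slow frequencies have many barriers

Let $\Pi=1_{[-3L,3L]}(H_0)$. Its rank $d$ is at most $3\rho L$. A tilde denotes an object formed from the compressions of $H_0$ and $V$ to $\Pi\mathcal H$. Put
$$v=c_0^2/(\rho^2v_0),$$
where the absolute constant $c_0$ is chosen in the next proof.

We call $\omega$ *slow at scale $L$* if $\|\tilde Q_t\|_{\rm av}\le v$ for all $|t|\ge m$. Compression preserves (1.4), so Proposition 2.1 gives
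$$\operatorname{mes}\{\omega\in\Omega\text{ not slow at scale }L\}\le C/\log\log L. \tag{3.5}$$

**Proposition 3.2.** *Let $L$ be large and let $\omega$ be slow at scale $L$. There is a set $X\subset[L,2L]$ of measure at least $L/3$ such that $(x',\omega')\in\mathbb R\times\Omega$ is a barrier whenever*
$$|x'-x|+|\omega'-\omega|\le\tau\quad\text{for some }x\in X.$$
*The same holds in $[-2L,-L]$.*

*Proof.* Let $\eta/2\le|\operatorname{Im}z|\le\eta$. Since $[N,G]=-iGV'G$,
$$\|(N-n)G(z)P_n\|\le Cw^2. \tag{3.6}$$
Hence $(H_0-z)GP_0=P_0+(\omega N-V)GP_0$ has norm at most $Cw^2$. If $|\operatorname{Re}z|\le5L/2$, it follows that $\|\Pi^\perp GP_0\|\le Cw^2/L$. The identity $\Pi G=\tilde G\Pi-\tilde G\Pi V\Pi^\perp G$ then gives
$$b(z)\le\tilde b(z)+Cw^3/L.$$

Next, $\tilde b(z)\le\frac4w\|N\tilde G(z)P_0\|_2$. By (2.2), $\|Ne^{-it\tilde K}P_0\|_2^2=dt^2\|\tilde Q_t\|_{\rm av}^2$. For $|y|\ge\eta/2$ and large $L$, Plancherel's theorem gives
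$$\int_{\mathbb R}\tilde b(x+iy)^2dx\le\frac{32\pi d}{w^2}\int_0^\infty e^{-\eta t}t^2\|\tilde Q_t\|_{\rm av}^2dt\le\frac{32\pi d}{w^2}\big(2v^2\eta^{-3}+v_0^2m^3\big)\le C_2\rho^4v^2wL.$$
Summing over $|n|\le\ell$ and averaging over the arcs, we find
$$\int_L^{2L}\mathcal A(x,\omega)\,dx\le C_3\rho^4v^2mw^2L=C_3c_0^4\,\frac{mw^2}{v_0^2}\,L.$$
We fix $c_0$ by $C_3c_0^4=\epsilon_0/4$.

By (3.1), at most $9\rho\ell L$ eigenvalues $\mu$ lie within distance $1$ of $[L,2L]$. Therefore
$$\int_L^{2L}\sum_\mu\log^+\frac{2\eta}{|x-\mu|}\,dx\le36\rho\eta\ell L\le mL/4.$$
Let $X$ be the set of $x\in[L,2L]$ for which
$$\mathcal A(x,\omega)\le\frac{\epsilon_0mw^2}{v_0^2},\qquad\sum_\mu\log^+\frac{2\eta}{|x-\mu|}\le m,\qquad\min_\mu|x-\mu|\ge2\ell^{-2}.$$
These conditions fail on sets of measure at most $L/4$, $L/4$ and $CL/\ell$, respectively. So $\operatorname{mes}X\ge L/3$.

Now move $(x,\omega)$ by at most $\tau$. By (3.2), each $x-\mu$ changes by at most $\ell^{-3}$, so its modulus is at worst halved. By (3.6) and the resolvent identity, each $G(z)P_n$ with $|n|\le\ell$ changes by at most $C\tau w^2\ell$. Thus $\mathcal A$ changes by at most $C\tau w^3\ell^2\le C$.

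All three conditions (3.4) therefore hold at the new point, and Lemma 3.1 applies. The proof for $[-2L,-L]$ is identical. $\square$

## 4. Estimates in $\omega$ and the elimination of the quasi-energy

We first show that, for most slow $\omega$, every progression $E+\omega\mathbb Z$ meets a barrier.

**Lemma 4.1.** *For large $L$ there is a set $\mathcal E_L\subset\Omega$ of measure at most $L^{-1/4}$ with the following property. Let $\omega\notin\mathcal E_L$ be slow at scale $L$. Then for every $E\in[0,2]$ there are integers $n^\pm$, with $L/3<\pm n^\pm<3L$, such that both $(E+n^\pm\omega,\omega)$ are barriers.*

*Proof.* Divide $\Omega$ into $O(1/\tau)$ intervals of length at most $\tau/2$. In each interval that contains a slow frequency, fix one such frequency. In its set $X\subset[L,2L]$, choose $1$-separated points $x_1,\dots,x_J$ with $J\ge L/6$.

Let $\omega$ lie in this interval. If $|E+n\omega-x_j|\le\tau/2$ for some $n$ and $j$, we can take $n^+=n$. Suppose that this fails for some $E$. Then every $(x_j-E)/\omega$ is at distance more than $\tau/4$ from $\mathbb Z$.

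Let $f$ be the tent function on $\mathbb R/\mathbb Z$ with support $[-\tau/4,\tau/4]$ and integral $1$. Its Fourier coefficients are nonnegative and sum to $4/\tau$. Since $\sum_jf((x_j-E)/\omega)=0$,
$$J\le\sum_{k\ne0}\hat f(k)|\Xi_k(\omega)|,\qquad\Xi_k(\omega)=\sum_{j=1}^Je^{2\pi ikx_j/\omega}. \tag{4.1}$$
This condition no longer involves $E$.

We have $\int_\Omega|\Xi_k|^2d\omega\le CJ$ for $k\ne0$. To see this, substitute $y=1/\omega$ and majorize $1_{[1/2,1]}$ by a nonnegative function whose Fourier transform is supported in $(-1,1)$. The off-diagonal terms then vanish.

Hence (4.1) holds on a set of measure at most $C\tau^{-1}L^{-1/2}$. Summing over the intervals and both signs gives $C\tau^{-2}L^{-1/2}\le Cm^{24}L^{-1/2}\le L^{-1/4}$. $\square$

The next lemma is the eigenvalue variation argument of [W, Lemma 4.3]. Here it needs no information on the eigenfunctions.

**Lemma 4.2.** *Let $R$ be large and $0<\kappa<1$. Outside a set of $\omega\in\Omega$ of measure at most $CR^8\kappa$, no $E\in[0,2]$ lies within $\kappa$ of both $\sigma(K_\Lambda)$ and $\sigma(K_{\Lambda'})$, for any disjoint integer intervals $\Lambda,\Lambda'\subset[-R,R]$.*

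*Proof.* Let $\Lambda$ lie to the left of $\Lambda'$, and let $\mu_1,\mu_2$ be eigenvalue branches of $K_\Lambda,K_{\Lambda'}$. By (3.2), $(\mu_1-\mu_2)'\ge1$. So $|\mu_1-\mu_2|\le2\kappa$ on a set of measure at most $4\kappa$.

A branch that comes within $1$ of $[0,2]$ for some $\omega\in\Omega$ lies in $[-R-3,R+3]$ at $\omega=1$. By (3.1), each interval has $O(R^2)$ such branches. There are $O(R^4)$ pairs of intervals. $\square$

## 5. Proofs of the Theorem and the Corollaries

Consider scales $L_k$ such that, for large $k$,
$$100L_k\le L_{k+1}\le\exp\big((\log L_k)^2\big). \tag{5.1}$$
Let $m_k$ be the value of $m$ at scale $L_k$, and put
$$P_k^{\rm in}=1_{|N|\le L_k/3},\qquad P_k^{\rm out}=1_{3L_k\le|N|<3L_{k+1}}.$$

**Proposition 5.1.** *For almost every $\omega\in\Omega$ that is slow at all but finitely many $L_k$, the following holds for all large $k$. For every Borel function $f$ supported in $[0,2]$ with $|f|\le1$,*
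$$\|P_k^{\rm out}f(K)P_k^{\rm in}\|\le e^{-m_k/3}. \tag{5.2}$$

*Proof.* Apply Lemma 4.1 at each scale, and Lemma 4.2 with $R=3L_{k+2}$ and $\kappa=e^{-m_k/2}$. By (5.1), $L_{k+2}=e^{o(m_k)}$. The exceptional measures are thus summable. By the Borel–Cantelli lemma, we may assume that both conclusions hold for all large $k$.

Fix such a $k$, and write $m=m_k$. Partition $[0,2]$ into at most $3e^{2m}$ intervals $\Delta$ of length at most $e^{-2m}$. Fix one of them and a point $E\in\Delta$. The barriers for $E$ at scales $L_k$ and $L_{k+2}$ define three disjoint intervals:
$$\Lambda_-=[n_{k+2}^-,n_k^-),\qquad\Lambda_0=[n_k^-,n_k^+],\qquad\Lambda_+=(n_k^+,n_{k+2}^+].$$

Let $\psi$ be a unit vector in the range of $1_\Delta(K)$. By (3.3), its restriction to the sites within distance $m^2$ of the four endpoints has norm at most $e^{-2m+o(m)}$. For each of the three intervals $\Lambda$, (1.4) then gives
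$$\|(K_\Lambda-E)P_\Lambda\psi\|\le\|(K-E)\psi\|+\|P_\Lambda VP_{\Lambda^c}\psi\|\le e^{-2m+o(m)}.$$

By Lemma 4.2, either $\|G_{\Lambda_0}(E)\|\le e^{m/2}$, or both $\|G_{\Lambda_\pm}(E)\|\le e^{m/2}$. Accordingly,
$$\|P_k^{\rm in}1_\Delta(K)\|\le e^{-3m/2+o(m)}\quad\text{or}\quad\|P_k^{\rm out}1_\Delta(K)\|\le e^{-3m/2+o(m)}.$$
Let $\mathcal I$ be the union of the intervals $\Delta$ of the first kind, and $\mathcal O$ the union of the others. The projections $1_\Delta(K)$ are mutually orthogonal, so the Cauchy–Schwarz inequality gives
$$\|P_k^{\rm in}1_{\mathcal I}(K)\|+\|P_k^{\rm out}1_{\mathcal O}(K)\|\le e^{-m/2+o(m)}.$$
Splitting $f=f1_{\mathcal I}+f1_{\mathcal O}$ proves (5.2). $\square$

*Pure point spectrum: proof of part (i).*

Take $L_k=\exp\exp(2^k)$, which satisfies (5.1). The bounds (3.5) are summable along this sequence. So (5.2) holds for almost every $\omega$.

Let $\phi$ have finitely many Fourier components, and put $\psi=1_{[0,2]}(K)\phi$. By (5.2),
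$$\sup_t\|1_{|N|\ge R}\,e^{-itK}\psi\|\to0\quad\text{as }R\to\infty.$$
The operator $1_{|N|<R}1_{[0,2]}(K)$ is compact, because $H_0$ has compact resolvent and $V$ is bounded. Thus the orbit of $\psi$ is precompact, and $\psi$ lies in the pure point subspace. Such vectors are dense in the range of $1_{[0,2]}(K)$. By (2.1), the whole spectrum is pure point.

Now let $E\in[0,2]$, and take $f=1_{\{E\}}$ in (5.2). Since $L_{k+1}=e^{o(m_k)}$, the Fourier coefficients of $1_{\{E\}}(K)\phi$ decay faster than any power. These vectors are dense in the eigenspace, so the Gram–Schmidt process gives a basis in $C^\infty(\mathbb T;\mathcal H)$. The equation $H_0\psi=(E+\omega N-V)\psi$ places it in $C^\infty(\mathbb T;D(H_0))$. Powers of $S$ give the other eigenspaces. $\square$

*Bounded Sobolev norms: proof of part (ii).*

Take $v_0=c_0/\rho$. Then $v=v_0$, and by (2.2) every $\omega$ is slow at every scale. Part (ii) follows from the next lemma.

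**Lemma 5.2.** *For almost every $\omega\in\Omega$ that is slow at all large scales, (1.6) holds for every admissible $r$.*

*Proof.* Take $L_k=100^k$, and let $f$ be as in Proposition 5.1. The blocks $P_k^{\rm out}f(K)P_l^{\rm out}$ have norm at most $1$. For large $k\ge l+2$, they have norm at most $e^{-m_k/3}$. The finitely many remaining Fourier modes form one more block, which obeys the same bounds. Schur's test gives
$$\|\langle N\rangle^rf(K)\langle N\rangle^{-r}\|\le C, \tag{5.3}$$
uniformly in $f$. Here and below, constants may depend on $\omega$ and $r$.

For integers $0\le a\le r$, let $\mathcal X_a$ be the space with norm $\|\langle H_0\rangle^a\langle N\rangle^{r-a}\psi\|$. By admissibility and interpolation, $V$ is bounded on $\mathcal X_a$ for $a<r$. The operator $G_0=(H_0-\omega N+iy)^{-1}$ has norm at most $1/y$ on each $\mathcal X_a$, and it maps $\mathcal X_a$ boundedly into $\mathcal X_{a\pm1}$. For large $y$, the identities
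$$(K+iy)^{-1}=(1+G_0V)^{-1}G_0=G_0(1+VG_0)^{-1}$$
show that $(K+iy)^{-r}$ maps $\mathcal X_r$ to $\mathcal X_0$, and $\mathcal X_0$ to $\mathcal X_r$.

Apply (5.3) to the function $(\lambda+iy)^{2r}f(\lambda)$. It follows that $f(K)$ is bounded on $\mathcal X_r=L^2(\mathbb T;\mathcal H^r)$, with norm at most $C\sup|f|$. Since $S$ is unitary on $\mathcal X_r$, the same holds for $f$ supported in any interval $[l\omega,(l+1)\omega)$. Summing over $l\in\mathbb Z$, we obtain
$$\sup_t\|e^{-itK}(1+K^2)^{-1}\|_{\mathcal X_r\to\mathcal X_r}<\infty. \tag{5.4}$$

The propagator $U(t,s)$ is bounded on $\mathcal H^r$, uniformly for bounded $|t-s|$. Indeed, the Dyson series bounds it on $\mathcal H^{r-1}$. Differentiating (1.2) in time then bounds $\partial_tu$, and hence $H_0u$, in that space.

Fix a nonzero $\vartheta\in C_c^\infty(0,2\pi)$. For $u_0\in\mathcal H^r$, put $\psi(\theta)=\vartheta(\theta)U(\theta/\omega,0)u_0$. Then
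$$(1+K^2)\psi=(\vartheta-\omega^2\vartheta'')\,U(\theta/\omega,0)u_0.$$
For $t\in(2\pi/\omega)\mathbb Z$, (1.5) gives $e^{-itK}\psi=\vartheta(\theta)U(t+\theta/\omega,0)u_0$. So (5.4) and the local bound imply (1.6). $\square$

*Proof of Corollary 1.*

Condition (1.3) holds with $\rho=\operatorname{Area}(M)/2\pi$. For closed surfaces this follows from Weyl's law. For open sets of finite area it is the Berezin–Li–Yau bound $\mathcal N(\lambda)\le\operatorname{Area}(M)\lambda/2\pi$ [LY]. Parts (a) and (b) now follow from the Theorem and interpolation.

For (c), subtract from $V(\cdot,\theta)$ its mean over $M$. This only multiplies solutions by a phase. Let $e_j$ be an orthonormal eigenbasis of $-\Delta$, with eigenvalues $\lambda_j$. We use the quantum ergodicity theorem together with its off-diagonal part [Z, Su]. It states that, if the geodesic flow is ergodic and $a\in C^\infty(M)$ has mean zero, then
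$$\lim_{\delta\to0}\limsup_{\lambda\to\infty}\frac1{\mathcal N(\lambda)}\sum_{\substack{\lambda_i,\lambda_j\le\lambda\\|\sqrt{\lambda_i}-\sqrt{\lambda_j}|\le\delta}}|\langle e_i,ae_j\rangle|^2=0. \tag{5.5}$$

For the compression at scale $L$, let $\mathcal L_0A=-i\omega A'+[\tilde H_0,A]$. Then
$$\|(\mathcal L_0-i)^{-1}\tilde V'\|_{\rm av}^2=\sum_k\frac{k^2}d\sum_{\lambda_i,\lambda_j\le3L}\frac{|\langle e_i,V_ke_j\rangle|^2}{1+(\lambda_i-\lambda_j-k\omega)^2}.$$
The $k$-th term is at most $k^2\|V_k\|^2$. For fixed $k$ and large $R$, the pairs with $|\lambda_i-\lambda_j|>R$ contribute $O(R^{-2})$. By (5.5), the other pairs contribute $o(1)$ as $L\to\infty$. So the whole sum tends to zero.

Since $\|\tilde{\mathcal L}-\mathcal L_0\|\le2\|V\|$, we also have $\|(\tilde{\mathcal L}-i)^{-1}\tilde V'\|_{\rm av}\to0$. For $|t|\ge1$ we have $|\varphi(ty)|\le3/|y-i|$. By (2.3), every $\omega$ is therefore slow at all large scales, and Lemma 5.2 applies. $\square$

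*Proof of Corollary 2.*

We may assume that $\omega_2>0$ and that $\omega_2/\omega_1$ is irrational. Apply the Theorem with
$$\mathcal H=L^2(\mathbb T;\mathbb C^p),\qquad H_0=-i\omega_1\partial_{\theta_1},\qquad V(\theta_2)=H(\cdot,\theta_2).$$
Write $\partial=\omega_1\partial_{\theta_1}+\omega_2\partial_{\theta_2}$. For almost every $\omega_2$, the operator $K=-i\partial+H$ has a basis of eigenfunctions that are smooth in $\theta_2$. The eigenvalue equation expresses $\partial_{\theta_1}\psi$ through $\partial_{\theta_2}\psi$ and $\psi$. By induction, these eigenfunctions are smooth on $\mathbb T^2$.

Let $\psi,\psi'$ be smooth eigenfunctions, with eigenvalues $E,E'$. Their pointwise inner product $q=\psi^*\psi'$ satisfies $-i\partial q=(E'-E)q$. Hence $|\psi|$ is constant, and $K(q\psi)=E'q\psi$.

Choose a maximal family $\psi_1,\dots,\psi_J$ of smooth eigenfunctions that are orthonormal at every point. For any smooth eigenfunction $\psi'$, the function
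$$\psi'-\sum_j(\psi_j^*\psi')\psi_j$$
solves the same eigenvalue equation. It has constant length and is pointwise orthogonal to the family. By maximality, it vanishes.

The eigenfunctions are complete, so $J=p$. Let $P$ have columns $\psi_1,\dots,\psi_p$, and let $H_\infty$ be the diagonal matrix of their eigenvalues. Then $(-i\partial+H)P=PH_\infty$, which is the assertion. $\square$
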